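\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{amsthm,thmtools,thm-restate}
\usepackage{hyperref}

\declaretheorem{theorem}
\declaretheorem[numberwithin=section]{lemma}
\declaretheorem{proposition}
\declaretheorem{corollary}
\theoremstyle{definition}
\declaretheorem[sibling=lemma]{definition}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\thispagestyle{empty}
\centerline{\Large\bf Helly Coxeter groups}

\vspace{10mm}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent {\footnotesize {\bf Abstract.}
We determine which finitely generated Coxeter groups act geometrically on Helly graphs: they are the ones whose irreducible affine parabolic subgroups all have type $\wt A_1$, $\wt A_3$, $\wt B_n$, $\wt C_n$, or $\wt D_n$. We also prove that every finitely generated Coxeter group has a Helly subgroup of finite index. This answers, for Coxeter groups, a question of Chalopin, Chepoi, Genevois, Hirai, and Osajda. The passage to a subgroup cannot be avoided even in the larger class of weakly modular graphs: the Coxeter groups of types $\wt E_7$ and $\wt E_8$ do not act geometrically on any such graph.}

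\section{Introduction}\label{s:intro}

Coxeter groups and groups acting on Helly graphs are two classes of nonpositively curved groups with a rich combinatorial theory. A graph is \emph{Helly} if every family of pairwise intersecting balls has a common vertex, and a group is \emph{Helly} if it acts geometrically on such a graph. Hyperbolic groups and CAT(0) cubical groups are Helly, and Helly groups are biautomatic and act geometrically on injective metric spaces~\cite{CCGHO}. However, the $(3,3,3)$ triangle group is not Helly~\cite{Hoda}. The problem of deciding which Coxeter groups are Helly, or virtually Helly, goes back to the questions closing~\cite{CCGHO} (Section~\ref{s:related} describes the cases known so far).

In this article we solve this problem. All Coxeter groups are assumed to be finitely generated. Our main result says that the Helly property can be read from the affine subdiagrams of the Coxeter diagram (the terminology is fixed in Section~\ref{s:prel}).

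\begin{restatable}{theorem}{thmain}\label{t:main}
For a Coxeter system $(W,S)$, the following are equivalent:
\begin{itemize}
\item[(i)] $W$ is a Helly group;
\item[(ii)] $W$ acts properly and coboundedly on an injective metric space;
\item[(iii)] every irreducible affine subset of $S$ has type $\wt A_1$, $\wt A_3$, $\wt B_n$, $\wt C_n$, or $\wt D_n$, i.e., the Coxeter diagram has no induced subdiagram of type $\wt A_2$, $\wt A_n$ $(n\ge 4)$, $\wt E_6$, $\wt E_7$, $\wt E_8$, $\wt F_4$, or $\wt G_2$.
\end{itemize}
\end{restatable}

For instance, all even Coxeter groups are Helly. Hierarchically hyperbolic groups satisfy (ii) by~\cite{HHP}, so a Coxeter group violating (iii) is not a hierarchically hyperbolic group. The obstruction in (iii) is caused by the point groups of affine subgroups, and it disappears in a subgroup of finite index.

\begin{restatable}{theorem}{thvirtual}\label{t:virtual}
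Every Coxeter group has a Helly subgroup of finite index.
\end{restatable}

The construction also has the following consequence.

\begin{corollary}\label{c:median}
Every Coxeter group is coarse median in the sense of Bowditch~\cite{Bow}.
\end{corollary}

Our approach resembles the structure theory of bucolic graphs due to Bre\v sar, Chalopin, Chepoi, Gologranc, and Osajda~\cite{BCCGO}. A bucolic graph need not be median, but its non-median behavior is confined to its prime gated subgraphs. The gate maps realize the graph as a retract of the product of its primes, and global statements are then proved prime by prime. A similar picture holds in a Coxeter group, up to a bounded error. The walls provide the median part, and the irreducible affine parabolic subgroups play the role of the primes. We replace the geometry of each prime by a cubical grid, and we show that every consistent choice of sides of walls and of positions in the grids is close to an element of the group.

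Helly graphs and bucolic graphs are both weakly modular. It has been asked whether weak modularity is general enough to cover all Coxeter groups; see~\cite{CCHO,Munro}. By Theorem~\ref{t:virtual} this is true up to finite index. For the groups themselves the answer is negative.

\begin{restatable}{theorem}{thwm}\label{t:wm}
The Coxeter groups of types $\wt E_7$ and $\wt E_8$ do not act geometrically on weakly modular graphs.
\end{restatable}

\medskip\noindent
{\bf Structure of the article.}
Section~\ref{s:prel} contains the definitions and the standard facts that we use, and Section~\ref{s:related} discusses earlier work. In Section~\ref{s:proj} we study projections to affine parabolic subgroups and to half-spaces. The Helly graph is constructed in Section~\ref{s:constr}. Theorems~\ref{t:main} and~\ref{t:virtual} and Corollary~\ref{c:median} are deduced in Section~\ref{s:proofs}, and Theorem~\ref{t:wm} is proved in Section~\ref{s:wm}.

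\section{Preliminaries}\label{s:prel}

\subsection{Graphs and injective spaces}
Graphs are connected and simple, and carry their path metric $d$. An isometric action on a metric space is \emph{proper} if, for every point $z$ and every $r$, only finitely many group elements move $z$ by at most $r$. It is \emph{cobounded} if the translates of some ball cover the space. A proper cobounded action on a locally finite graph is called \emph{geometric}.

\begin{definition}[Weakly modular graphs]
A graph is \emph{weakly modular} if the following holds for every vertex $u$ and all distinct vertices $v,w$ with $d(u,v)=d(u,w)=k\ge1$. If $v$ and $w$ are adjacent, or have a common neighbor at distance $k+1$ from $u$, then they have a common neighbor at distance $k-1$ from $u$.
\end{definition}

By~\cite{Chepoi}, any three vertices $x_1,x_2,x_3$ of a weakly modular graph have an \emph{equilateral quasi-median}. This is a triple $y_1,y_2,y_3$ with $d(y_1,y_2)=d(y_2,y_3)=d(y_3,y_1)$ and
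$$d(x_i,x_j)=d(x_i,y_i)+d(y_i,y_j)+d(y_j,x_j)\qquad (i\ne j).$$

\begin{definition}[Injective spaces]
A metric space $X$ is \emph{injective} if closed balls with centers $z_i$ and radii $r_i$ have a common point whenever $d(z_i,z_j)\le r_i+r_j$ for all $i,j$.
\end{definition}

Injective spaces are geodesic. A real function $f$ on a metric space is \emph{admissible} if $f(x)+f(y)\ge d(x,y)$ for all $x,y$. We need three known results.

\begin{itemize}
\item[(I1)] A Helly group acts properly and coboundedly on an injective space~\cite{CCGHO}.
\item[(I2)] If $X$ is injective, then there is a map $p$ from the admissible functions on $X$ to $X$, equivariant under isometries, such that $d(p(f),x)\le f(x)$ and $d(p(f),p(g))\le\|f-g\|_\infty$; see~\cite{Dress} and~\cite[Section 3]{Lang}.
\item[(I3)] An injective normed space of finite dimension $n$ is linearly isometric to $\ell_\infty^n$~\cite{Nachbin}.
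\end{itemize}

\subsection{Coxeter groups and roots}
Let $(W,S)$ be a Coxeter system with $S$ finite and with word metric $\ell$. Let $V$ be the real vector space with basis $(\alpha_s)_{s\in S}$, endowed with the form $B(\alpha_s,\alpha_t)=-\cos(\pi/m_{st})$ and the standard action of $W$. The \emph{roots} are the elements of $\Phi=\{w\alpha_s:w\in W,\ s\in S\}$. The reflection in a root $\alpha$ is $s_\alpha v=v-2B(v,\alpha)\alpha$. For $J\subseteq S$ we put $W_J=\langle J\rangle$, $V_J=\operatorname{span}\{\alpha_s:s\in J\}$, and $\Phi_J=\Phi\cap V_J$; the last set is the root system of $W_J$. The elements of $S\setminus J$ commuting with all of $J$ form the set $J^\perp$.

Let $\hgt(v)$ be the sum of the coefficients of $v\in V$, and put $v(x)=\hgt(x^{-1}v)$ for $x\in W$. We identify a root $\alpha$ with the subset $\{x\in W:\alpha(x)>0\}$ of $W$, whose complement is $-\alpha$. Thus expressions like $x\in\alpha$ and $\alpha\subseteq\beta$ refer to subsets, while sums refer to vectors. Two roots $\alpha,\beta$ \emph{cross} if all four sets $\pm\alpha\cap\pm\beta$ are nonempty. They are \emph{nested} if one contains the other. We denote by $\Phi(x,y)$ the set of roots containing $y$ but not $x$.

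In the following list, (C1) and (C5) are classical~\cite{Hum,Davis}. For (C2) see~\cite{BH,Fu}, and for (C3) see~\cite{NR}. Statement (C4) is Fu's extension~\cite{Fu} of the finiteness theorem of Brink and Howlett~\cite{BH}.

\begin{itemize}
\item[(C1)] The coefficients of a root are all nonnegative or all nonpositive, and its support is connected in the Coxeter diagram. We have $\ell(x,y)=|\Phi(x,y)|$, and $\Phi(x,y)\subseteq\Phi(x,z)$ if $y$ lies on a shortest path from $x$ to $z$. Each coset $wW_I$ has a unique element $g$ nearest to $x$, the \emph{gate} of $x$, and $\Phi(x,g)\cap w\Phi_I=\emptyset$.
\item[(C2)] Two roots $\alpha,\beta$ are nested if and only if $B(\alpha,\beta)\ge1$. Hence they cross if and only if $|B(\alpha,\beta)|<1$. The set $\cC$ of values of $B$ on pairs of crossing roots is finite.
\item[(C3)] There is an $N$ such that any family of pairwise crossing roots has at most $N$ members.
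\item[(C4)] For every $R$, only finitely many roots $\alpha$ with $1\notin\alpha$ are contained in at most $R$ roots $\gamma$ with $1\notin\gamma$.
\item[(C5)] Suppose that $B(v,\alpha_s)\le0$ for all $s\in S$. Then $wv-v$ has nonnegative coefficients for every $w\in W$. If also $B(wv,\alpha_s)\le 0$ for all $s$, then $w\in W_I$ for $I=\{s:B(v,\alpha_s)=0\}$, and so $wv=v$.
\end{itemize}

\subsection{Flats and grids}\label{s:flats}
A subset $J\subseteq S$ is \emph{irreducible affine} if its diagram is connected and $B$ is positive semidefinite and degenerate on $V_J$. Equivalently, the diagram is connected and some vector $\delta_J\in V_J$ with positive coefficients is orthogonal to $V_J$. The isotropic vectors of $V_J$ are then the multiples of $\delta_J$, and we normalize $\hgt(\delta_J)=1$. The type $\wt A_1$ is included. Note that $B(\delta_J,\alpha_s)\le0$ for all $s$, with equality exactly for $s\in J\cup J^\perp$.

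\begin{definition}[Flats]
A \emph{flat} $P$ is given by a vector $\delta_P=w\delta_J$, where $w\in W$ and $J$ is irreducible affine. We put
$$V_P=wV_J,\qquad \Phi_P=w\Phi_J,\qquad W_P=wW_Jw^{-1},\qquad R_P=wW_{J\cup J^\perp}.$$
\end{definition}

By (C5), these objects and $J$ depend only on $\delta_P$, and distinct flats have non-proportional vectors. The stabilizer of $\delta_J$ is $W_J\times W_{J^\perp}$, whose second factor acts trivially on $V_J$. Again by (C5), every $\delta_P$ has nonnegative coefficients. Hence $\delta_P(x)>0$ for all $x\in W$, and $B(\delta_P,\delta_Q)\le0$ for all flats $P,Q$. Translating to the case $w=1$, we obtain from (C1) the following properties of a root $\gamma$.

\begin{itemize}
\item[(F1)] $B(\gamma,\delta_P)=0$ if and only if $\gamma\in\Phi_P$ or $\gamma$ is orthogonal to $V_P$.
\item[(F2)] If $\gamma$ meets $R_P$, then $B(\gamma,\delta_P)\le0$.
\item[(F3)] If $\gamma$ contains $x$ but not the gate of $x$ in $R_P$, then $B(\gamma,\delta_P)>0$.
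\end{itemize}

The form $B$ makes $E_P=\{p\in V_P^*:p(\delta_P)=1\}$ a Euclidean space, on which $W_P$ acts as a cocompact reflection group~\cite[Section 6.5]{Hum}. A root $\alpha\in\Phi_P$ is an affine function on $E_P$ with gradient of length one. Its zero set is a \emph{wall}, and the walls cut $E_P$ into bounded \emph{alcoves}. The roots of $\Phi_P$ nested with $\alpha$ are the vectors $\alpha+n\lambda\delta_P$, $n\in\ZZ$, for some $\lambda>0$ depending on $\alpha$. Only finitely many values of $\lambda$ and finitely many isometry types of wall arrangements occur. In particular, two points of $E_P$ are far apart if and only if many parallel walls separate them, uniformly in $P$.

The \emph{projection} $\pi_P\colon W\to E_P$ sends $x$ to the functional $v\mapsto v(x)/\delta_P(x)$. For $\alpha\in\Phi_P$ we have $x\in\alpha$ if and only if $\alpha(\pi_P(x))>0$. Projections are equivariant: $\pi_{gP}(gx)=g\pi_P(x)$. Hence $\pi_P(W_Px)$ meets every alcove, for every $x\in W$.

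\begin{definition}[Grids]
A \emph{grid} in $E_P$ is the set of hyperplanes $\{t_i=n\}$, $n\in\ZZ$, for some system of affine coordinates $(t_i)$ on $E_P$. Its \emph{coordinate functions} are the functions $\pm t_i+n$, $n\in\ZZ$. A \emph{grid system} is a choice of a grid in $E_P$ for every flat $P$.
\end{definition}

\section{Related work}\label{s:related}

Niblo and Reeves~\cite{NR} showed that a Coxeter group acts properly on a locally finite CAT(0) cube complex. By the work of Caprace and M\"uhlherr~\cite{CM}, this action is cocompact exactly when $S$ has no irreducible affine subset with at least three elements. Joining the vertices of each cube turns a CAT(0) cube complex into a Helly graph~\cite{BV}, so these Coxeter groups are Helly.

At the other extreme, Hoda~\cite{Hoda} proved that a crystallographic group is Helly if and only if its point group preserves a norm isometric to the $\ell_\infty$-norm. This is Theorem~\ref{t:main} for affine groups, and the last step of our proof of (ii)$\Rightarrow$(iii) is his argument. The analogous statement for hierarchically hyperbolic groups is due to Petyt and Spriano~\cite{PS}. Osajda and Valiunas~\cite{OV} proved that groups hyperbolic relative to Helly subgroups are Helly. Together with Caprace's description of relatively hyperbolic Coxeter groups~\cite{CapRH}, this covers Coxeter groups with isolated flats. These results do not settle the case of an irreducible non-affine Coxeter group that contains a Euclidean triangle group and is not relatively hyperbolic. Biautomaticity, one of the main consequences of the Helly property, was established for all Coxeter groups by Osajda and Przytycki~\cite{OP} by a different method.

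Bucolic graphs~\cite{BCCGO} and, more generally, weakly modular graphs~\cite{CCHO} were proposed as a common setting for cubical and simplicial nonpositive curvature. Munro~\cite{Munro} proved that the Coxeter groups of type $\wt A_n$ act geometrically on weakly modular graphs, and Haettel and Huang~\cite{HH} treated buildings of this type. Thus the obstruction in Theorem~\ref{t:wm} is different from the one in Theorem~\ref{t:main}.

Several of our tools have precedents. The use of long chains to produce coarsely injective metrics is due to Haettel, Hoda, and Petyt~\cite{HHP}, and it was developed for systems of walls by Petyt and Zalloum~\cite{PZ}; the metric of Subsection~\ref{s:metric} is of this kind. Lemma~\ref{l:hull} is the classical discrete injective hull, see~\cite{CCGHO}. Chains of walls were studied by means of the form $B$ by Caprace~\cite{Cap}. Lemma~\ref{l:parallel} is known, see~\cite{Cap,Dyer}, and we prove it for completeness. Lemma~\ref{l:proj}(4) is an analogue of Behrstock's inequality~\cite{Beh}, and Proposition~\ref{p:dense} is in the spirit of the realization theorem for hierarchically hyperbolic spaces~\cite{BHS}. Chain metrics do not in general give locally finite graphs. The main new points here are the coarse gates of Lemma~\ref{l:gate} and the local finiteness argument of Subsections~\ref{s:long} and~\ref{s:end}.

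\section{Projections to flats and to roots}\label{s:proj}

In this section all constants depend only on $(W,S)$.

\subsection{Parallel roots}

\begin{lemma}\label{l:eps}
There is an $\varepsilon>0$ with the following property. If $\alpha+n\delta$ is a root for all $n\in\ZZ$, then every root $\gamma$ satisfies $B(\gamma,\delta)=0$ or $|B(\gamma,\delta)|\ge\varepsilon$.
\end{lemma}

\begin{proof}
The terms of the arithmetic progression $B(\gamma,\alpha)+nB(\gamma,\delta)$ lying in $(-1,1)$ belong to the finite set $\cC$.
\end{proof}

\begin{lemma}\label{l:parallel}
If $\alpha,\beta$ are distinct roots with $B(\alpha,\beta)=1$, then $\alpha,\beta\in\Phi_P$ for some flat $P$, and $\beta-\alpha$ is a multiple of $\delta_P$.
\end{lemma}

\begin{proof}
The vector $\delta=\beta-\alpha$ is orthogonal to $\alpha$ and to itself. The reflection in $\alpha+n\delta$ sends $\alpha+(n\mp1)\delta$ to $-(\alpha+(n\pm1)\delta)$, so all vectors $\alpha+n\delta$ are roots. Letting $n\to\infty$ in (C1), we see that the nonzero coefficients of $w\delta$ have a common sign, for each $w\in W$. This sign is the same for $w\delta$ and $sw\delta$, since $s$ changes only one coefficient and the isotropic vector $w\delta$ is not a multiple of $\alpha_s$. Exchanging $\alpha$ and $\beta$ if necessary, we assume that it is always positive.

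Choose $w$ with $\hgt(w\delta)<\inf_{u\in W}\hgt(u\delta)+2\varepsilon$. Since $\hgt(sw\delta)=\hgt(w\delta)-2B(w\delta,\alpha_s)$, Lemma~\ref{l:eps} gives $B(w\delta,\alpha_s)\le0$ for all $s$. We may assume that $w=1$. Let $J$ be the support of $\delta$. From $B(\delta,\delta)=0$ we get $B(\delta,\alpha_s)=0$ for $s\in J$, and clearly $B(\delta,\alpha_s)<0$ for $s\notin J\cup J^\perp$. The root $\alpha+n\delta$ is orthogonal to $\delta$, so its support lies in $J\cup J^\perp$. For large $n$ this support contains $J$, and it is connected, so it equals $J$. Therefore $J$ is irreducible affine, $\delta$ is a multiple of $\delta_J$, and $\alpha,\beta\in\Phi_J$.
\end{proof}

\subsection{Bounded projections}
For $v\in V$ with $B(v,\delta_P)\neq0$, let $c_P(v)\in E_P$ be the functional $u\mapsto B(u,v)/B(\delta_P,v)$. Two flats $P,Q$ are \emph{transverse} if $B(\delta_P,\delta_Q)<0$. In this case we write $c_P(Q)$ for $c_P(\delta_Q)$, and for $\beta\in\Phi_Q$ we have
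\begin{equation}\label{e:sign}
B(\beta,\delta_P)>0\iff \beta(c_Q(P))<0 .
\end{equation}

\begin{lemma}\label{l:proj}
There is a constant $D$ such that for every flat $P$:
\begin{enumerate}
\item the alcoves of $E_P$ have diameter at most $D$;
\item if $\gamma$ is a root with $B(\gamma,\delta_P)>0$, then $\diam\pi_P(\gamma)\le D$.
\end{enumerate}
Moreover, for every flat $Q$ transverse to $P$:
\begin{enumerate}\setcounter{enumi}{2}
\item if $\beta\in\Phi_Q$ and $B(\beta,\delta_P)>0$, then $|\pi_P(x)-c_P(Q)|\le D$ for all $x\in\beta$;
\item every $x\in W$ satisfies $|\pi_P(x)-c_P(Q)|\le D$ or $|\pi_Q(x)-c_Q(P)|\le D$;
\item every $x\in R_P$ satisfies $|\pi_Q(x)-c_Q(P)|\le D$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\gamma$ be a root with $b=B(\gamma,\delta_P)>0$. By Lemma~\ref{l:eps}, $b$ is bounded below by a positive constant. Let $x\in\gamma$, and put $p=\pi_P(x)$ and $c=c_P(\gamma)$. For $\alpha\in\Phi_P$, the root $\gamma'=s_\alpha\gamma=\gamma-2b\,\alpha(c)\,\alpha$ satisfies $B(\gamma',\delta_P)=b$. Since $s_{\gamma'}\delta_P$ is the vector of a flat, we have
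$$0<(s_{\gamma'}\delta_P)(x)=\delta_P(x)-2b\,\gamma(x)+4b^2\alpha(c)\alpha(x)<\delta_P(x)+4b^2\alpha(c)\alpha(x).$$
Hence $-\alpha(c)\alpha(p)<1/(4b^2)$ for all $\alpha\in\Phi_P$. If $p$ and $c$ were far apart, then some wall would separate them and be far from both, contradicting this inequality. So there is a constant $D_0$ such that
\begin{equation}\label{e:center}
|\pi_P(x)-c_P(\gamma)|\le D_0\quad\text{for all }x\in\gamma .
\end{equation}
Choose $D\ge3D_0$ satisfying (1). Then (2) holds.

For (3), consider the roots $\beta_n=\beta-n\lambda\delta_Q$, $n\ge0$. They are nonempty subsets of $\beta$, and $B(\beta_n,\delta_P)>0$. By \eqref{e:center}, $|c_P(\beta_n)-c_P(\beta)|\le2D_0$. Since $c_P(\beta_n)$ tends to $c_P(Q)$, one more application of \eqref{e:center} gives (3).

Finally, suppose that $|\pi_Q(x)-c_Q(P)|>D$. Then $c_Q(P)$ is outside the closure of the alcove of $\pi_Q(x)$, so some $\beta\in\Phi_Q$ contains $x$ and is negative at $c_Q(P)$. By \eqref{e:sign}, $B(\beta,\delta_P)>0$. Now (3) implies (4), and (F2) implies $x\notin R_P$, which proves (5).
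\end{proof}

\begin{lemma}\label{l:orth}
If two distinct flats $P,Q$ are not transverse, then $V_P$ is orthogonal to $V_Q$.
\end{lemma}

\begin{proof}
We have $B(\delta_P,\delta_Q)=0$. Suppose that $B(\beta,\delta_P)>0$ for some $\beta\in\Phi_Q$. Then Lemma~\ref{l:proj}(2) applies to all roots $\beta+n\lambda\delta_Q$. Their increasing union is $W$, whose projection is unbounded, a contradiction. As $\Phi_Q=-\Phi_Q$, every root of $\Phi_Q$ is orthogonal to $\delta_P$. By (F1) and the irreducibility of $\Phi_Q$, either $\Phi_Q$ is orthogonal to $V_P$ or $\Phi_Q\subseteq\Phi_P$. In the second case $\delta_Q$ is an isotropic vector of $V_P$, whence $Q=P$.
\end{proof}

We call such flats \emph{orthogonal}. A family of pairwise orthogonal flats has at most $|S|$ members, since choosing one root in each of them gives an orthonormal family.

\subsection{Coarse gates in roots}
For roots $\alpha,\beta$ we write $\alpha\ll\beta$ if $\alpha\subseteq\beta$ and $B(\alpha,\beta)>1$. This is equivalent to $-\beta\ll-\alpha$. It never holds for two roots of the same flat $P$, because $B$ is positive semidefinite on $V_P$.

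\begin{lemma}\label{l:sandwich}
{\rm (1)} If $\alpha,\beta\in\Phi_P$ and $\gamma$ is a root with $\alpha\subseteq\gamma\subseteq\beta$, then $\gamma\in\Phi_P$.

{\rm (2)} If four roots satisfy $\alpha\subseteq\alpha'\ll\beta'\subseteq\beta$, then $\alpha\ll\beta$.
\end{lemma}

\begin{proof}
In (1), both $\gamma$ and $-\gamma$ have unbounded projections to $E_P$. So $B(\gamma,\delta_P)=0$ by Lemma~\ref{l:proj}(2). Since $B(\gamma,\alpha)\ge1$, property (F1) gives $\gamma\in\Phi_P$. If (2) failed, then $B(\alpha,\beta)=1$, and by Lemma~\ref{l:parallel} and (1) the roots $\alpha',\beta'$ would belong to a common flat.
\end{proof}

A \emph{divergent sequence} is a finite sequence of roots $\alpha_1\gg\alpha_2\gg\dots\gg\alpha_n$. By Lemma~\ref{l:sandwich}(2), its subsequences are divergent as well. The next lemma says that roots behave like gated sets, up to an error that contains no long divergent sequence.

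\begin{lemma}\label{l:gate}
There is a constant $K$ with the following property. Let $x\in W$, let $\beta$ be a root, and let $y$ be an element of $\beta$ nearest to $x$. Then every root of $\Phi(x,y)$ contains $\beta$ or crosses $\beta$. A divergent sequence of roots of $\Phi(x,y)$ crossing $\beta$ has at most $K$ terms.
\end{lemma}

\begin{proof}
We may assume that $k=\ell(x,y)\ge1$. A shortest path from $x$ to $y$ enters $\beta$ only at its last edge, which joins $s_\beta y$ to $y$. A root $\gamma\in\Phi(x,y)\setminus\{\beta\}$ contains $y$ and $s_\beta y$ but not $x$. So three of the four sets $\pm\gamma\cap\pm\beta$ are nonempty, and the remaining one is $-\gamma\cap\beta$. This proves the first assertion.

Put $x'=s_\beta x$. Any path from $x$ to $x'$ has an edge from some $u\notin\beta$ to $s_\beta u\in\beta$. Since $\ell(x,s_\beta u)\ge k$ and $\ell(s_\beta u,x')=\ell(u,x)\ge k-1$, we get $\ell(x,x')\ge 2k-1=\ell(x,y)+\ell(y,x')$. Thus $\Phi(x,y)\subseteq\Phi(x,x')$. The set $\Phi(x,x')$ is invariant under $\eta\mapsto-s_\beta\eta$. Any two of its members intersect, and so do their complements; by (C2), the value of $B$ on them is greater than $-1$.

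Now let $\gamma,\eta\in\Phi(x,y)$ cross $\beta$, and suppose that $B(\gamma,\eta)>1$. Then
$$-1<B(\gamma,-s_\beta\eta)=2B(\gamma,\beta)B(\eta,\beta)-B(\gamma,\eta)<1 .$$
So $B(\gamma,-s_\beta\eta)$, $B(\gamma,\beta)$, and $B(\eta,\beta)$ all lie in $\cC$, and $B(\gamma,\eta)$ lies in a finite set depending only on $(W,S)$. By Ramsey's theorem, a sufficiently long divergent sequence of such roots contains $|S|+1$ roots on any two of which $B$ takes the same value $c>1$. Their Gram matrix has the nonzero eigenvalues $1-c$ and $1+|S|c$. Hence they are linearly independent, which is impossible in $V$.
\end{proof}

\section{From grid systems to Helly graphs}\label{s:constr}

This section is devoted to the following result.

\begin{proposition}\label{p:main}
If a subgroup $\Gamma$ of finite index in $W$ preserves a grid system, then $\Gamma$ is a Helly group.
\end{proposition}

Fix such a subgroup and such a grid system. From now on we measure distances in $E_P$ by $|p-q|=\max_i|t_i(p)-t_i(q)|$, where $(t_i)$ are the coordinates of the grid. There are finitely many $\Gamma$-orbits of flats, so these metrics are uniformly bi-Lipschitz to the Euclidean ones. We enlarge $D$ so that Lemma~\ref{l:proj} remains true. Next we choose $M\ge4D+2$ such that, whenever $p,q\in E_P$ and $|p-q|>M$, there are two parallel walls each of which strictly separates the closed balls of radius $2D+1$ around $p$ and $q$. Finally, we fix an integer $L>M$.

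\subsection{Structure of the construction}\label{s:metric}
For a coordinate function $t$ of $E_P$, we write $\{t>0\}$ for the set $\{x\in W:t(\pi_P(x))>0\}$, and similarly for other inequalities. A \emph{half-space} is a subset of $W$ which is a root or has the form $\{t>0\}$ or $\{t\ge0\}$. Half-spaces are nonempty, and the complement $h^c$ of a half-space $h$ is a half-space.

\begin{definition}[Orientations]
An \emph{orientation} is a family $\xi$ of pairwise intersecting half-spaces that contains $h$ or $h^c$ for every half-space $h$.
\end{definition}

If $h\in\xi$, then every half-space containing $h$ belongs to $\xi$. We identify $x\in W$ with the orientation consisting of all half-spaces containing $x$. A maximal family of pairwise intersecting half-spaces is an orientation: if $h$ is disjoint from one member, then $h^c$ meets all members. So every pairwise intersecting family extends to an orientation.

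\begin{definition}[Gaps and chains]
A \emph{gap} is a pair of half-spaces $(a,b)$ of one of the following two kinds:
\begin{itemize}
\item a \emph{root gap}: $a,b$ are roots and $b\ll a$;
\item a \emph{coordinate gap of $P$}: $a=\{t>0\}$ and $b=\{t\ge L\}$ for a coordinate function $t$ of $E_P$.
\end{itemize}
A \emph{chain} of length $n$ is a sequence of gaps $(a_1,b_1),\dots,(a_n,b_n)$ with $b_i\supseteq a_{i+1}$. It \emph{separates} an orientation $\xi$ from an orientation $\eta$ if $a_1\notin\xi$ and $b_n\in\eta$.
\end{definition}

In every gap we have $a\supsetneq b$; for coordinate gaps this follows from $L>2D$ and Lemma~\ref{l:proj}(1). So the gaps of a chain are distinct. If $(a,b)$ is a gap, then so is $(b^c,a^c)$, and therefore chains can be reversed.

Put $d(\xi,\xi)=0$. For $\xi\ne\eta$ put $d(\xi,\eta)=1+n$, where $n\in\{0,1,\dots,\infty\}$ is the supremum of the lengths of the chains separating $\xi$ from $\eta$.

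\begin{lemma}\label{l:metric}
The function $d$ is a $\Gamma$-invariant metric, possibly taking the value $\infty$.
\end{lemma}

\begin{proof}
Only the triangle inequality for three distinct orientations $\xi,\zeta,\eta$ needs a proof. Take a chain of length $n$ separating $\xi$ from $\eta$. The gaps with $b_i\in\zeta$ form an initial segment, which separates $\xi$ from $\zeta$. The gaps with $a_i\notin\zeta$ form a final segment, which separates $\zeta$ from $\eta$. At most one gap is in neither segment. Hence $n\le(d(\xi,\zeta)-1)+(d(\zeta,\eta)-1)+1$.
\end{proof}

We will see in Lemma~\ref{l:bound} that $d$ is finite on $W$. The required Helly graph will be the discrete injective hull of $(W,d)$. Its vertices are represented by orientations, thanks to the following lemma.

\begin{lemma}\label{l:realize}
For every admissible function $f\colon W\to\ZZ$ there is an orientation $\xi$ with $d(x,\xi)\le f(x)$ for all $x\in W$.
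\end{lemma}

\begin{proof}
If $f(x)=0$, let $H_x$ be the family of all half-spaces containing $x$. If $f(x)=r\ge1$, let $H_x$ consist of the half-spaces $b_r^c$, for all chains of length $r$ with $x\notin a_1$. An orientation containing $H_x$ is at distance at most $f(x)$ from $x$. So it suffices to show that any $h\in H_x$ and $h'\in H_y$ intersect.

This is clear if $f(x)=f(y)=0$, since then $x=y$. Otherwise let $f(x)\ge1$, and suppose that $h\cap h'=\emptyset$. If $f(y)=0$, then the chain defining $h$ separates $x$ from $y$. If $f(y)\ge1$, then the chain defining $h$, followed by the reverse of the chain defining $h'$, separates $x$ from $y$. In both cases $d(x,y)>f(x)+f(y)$, a contradiction.
\end{proof}

Two things remain to be shown. In Subsection~\ref{s:dense} we prove that orientations stay close to $W$, which gives coboundedness. In Subsections~\ref{s:long} and~\ref{s:end} we prove that only finitely many half-spaces matter near each element of $W$, which gives local finiteness.

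\subsection{Orientations are close to $W$}\label{s:dense}
In this subsection $\xi$ is an orientation at finite distance from some element of $W$, and no constant depends on $\xi$.

For each flat $P$ we define a point $\xi_P\in E_P$ by letting $t_i(\xi_P)$ be the largest integer $n$ with $\{t_i\ge n\}\in\xi$. This integer exists, since otherwise arbitrarily long chains of coordinate gaps would separate every element of $W$ from $\xi$. Thus $\xi$ contains $\{t_i\ge t_i(\xi_P)\}$ and $\{t_i<t_i(\xi_P)+1\}$ for every $i$. For $p\in E_P$, this has two immediate consequences.

\begin{itemize}
\item[(O1)] If $h\in\xi$ and all points of $\pi_P(h)$ are within $D$ of $p$, then $|\xi_P-p|\le D+1$.
\item[(O2)] If $|\xi_P-p|>D+1$, then there is an $h\in\xi$ such that no point of $\pi_P(h)$ is within $D$ of $p$.
\end{itemize}

Combining them with Lemma~\ref{l:proj}(4), we obtain:

\begin{itemize}
\item[(O3)] If $P,Q$ are transverse, then $|\xi_P-c_P(Q)|\le D+1$ or $|\xi_Q-c_Q(P)|\le D+1$.
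\end{itemize}

We compare $x\in W$ with $\xi$ in two ways. Let $\rho(x)$ be the supremum of the numbers of terms of divergent sequences of roots that belong to $\xi$ and do not contain $x$. Consecutive terms form gaps, so $\rho(x)\le d(x,\xi)$. For a flat $P$, put $e_P(x)=|\pi_P(x)-\xi_P|$. We call $P$ \emph{bad for $x$} if $e_P(x)>M$.

\begin{lemma}\label{l:roots}
There is an $x\in W$ with $\rho(x)\le N(2K+1)$.
\end{lemma}

\begin{proof}
Take $x_0\in W$ with $d(x_0,\xi)<\infty$, and let $\Psi$ be the set of roots of $\xi$ not containing $x_0$. Any two of them are nested or cross. By (C3) and Dilworth's theorem, $\Psi$ is a union of $m\le N$ nonempty sets $\Psi_1,\dots,\Psi_m$, each totally ordered by inclusion. Since $\rho(x_0)$ is finite, we can choose $\beta_i\in\Psi_i$ such that no $\alpha\in\Psi_i$ satisfies $\alpha\ll\beta_i$. For $i=1,\dots,m$, let $x_i$ be an element of $\beta_i$ nearest to $x_{i-1}$ in the word metric. Let $X_i$ be the set of roots of $\Phi(x_{i-1},x_i)$ crossing $\beta_i$. We show that $x=x_m$ works.

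Let $\alpha\in\xi$ be a root which does not contain $x_m$ and lies in none of the sets $\pm X_i$. If $x_{i-1}\in\alpha$ and $x_i\notin\alpha$ for some $i$, then $-\alpha\supseteq\beta_i$ by Lemma~\ref{l:gate}. This is impossible, because $\alpha$ and $\beta_i$ belong to $\xi$. So $\alpha$ contains none of $x_0,\dots,x_m$. It follows that $\alpha\in\Psi_i$ for some $i$, and $\alpha\subsetneq\beta_i$ because $x_i\in\beta_i\setminus\alpha$.

By the choice of $\beta_i$ and Lemma~\ref{l:sandwich}(2), a divergent sequence has at most one term that belongs to $\Psi_i$ and is contained in $\beta_i$. By Lemma~\ref{l:gate}, it has at most $K$ terms in each of $X_i$ and $-X_i$. Summing over $i$ gives the bound.
\end{proof}

\begin{lemma}\label{l:few}
For every $k$ there is an $n(k)$ such that, if $\rho(x)\le k$, then at most $n(k)$ flats are bad for $x$.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:orth} and Ramsey's theorem, it is enough to bound the size $m$ of a finite family of pairwise transverse bad flats. For each $P$ in the family, the choice of $M$ provides roots $\beta'_P\subsetneq\beta_P$ of $\Phi_P$, both positive on the ball of radius $2D+1$ around $\xi_P$ and negative on the ball of the same radius around $\pi_P(x)$. In particular, $x\notin\beta_P$. Write $P\to Q$ if $|\xi_P-c_P(Q)|\le D+1$. We claim that
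\begin{equation}\label{e:arrow}
P\to Q\quad\Longrightarrow\quad\beta_Q\ll\beta_P\ \text{ and }\ \beta_P\in\xi .
\end{equation}

Suppose that $P\to Q$. Then $\beta'_P$ is positive on the ball of radius $D$ around $c_P(Q)$. Since $P$ is bad, $|\pi_P(x)-c_P(Q)|>D$, and so $|\pi_Q(x)-c_Q(P)|\le D$ by Lemma~\ref{l:proj}(4). Hence $\beta_Q$ is negative at $c_Q(P)$, that is, $B(\beta_Q,\delta_P)>0$. By Lemma~\ref{l:proj}(3) we get $\beta_Q\subseteq\beta'_P\subsetneq\beta_P$. If $B(\beta_Q,\beta_P)=1$, then these three roots lie in a common flat, by Lemmas~\ref{l:parallel} and~\ref{l:sandwich}(1). The vector of this flat is proportional to $\beta_P-\beta_P'$, so the flat is $P$. This contradicts $B(\beta_Q,\delta_P)>0$. Thus $\beta_Q\ll\beta_P$.

Since $Q$ is bad, $|\xi_Q-c_Q(P)|>M-D>D+1$. By (O2) and Lemma~\ref{l:proj}(4), there is an $h\in\xi$ such that all points of $\pi_P(h)$ are within $D$ of $c_P(Q)$. Then $h\subseteq\beta_P$, so $\beta_P\in\xi$. This proves \eqref{e:arrow}.

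By (O3), any two flats of the family are joined by an arrow in at least one direction. As every tournament has a Hamiltonian path, we can enumerate the family so that $P_1\to P_2\to\dots\to P_m$. By \eqref{e:arrow}, the roots $\beta_{P_1},\dots,\beta_{P_{m-1}}$ belong to $\xi$ and form a divergent sequence. Hence $m\le k+1$.
\end{proof}

\begin{lemma}\label{l:bound}
If $\rho(x)\le k$ and $e_P(x)\le M'$ for all flats $P$, then
$$d(x,\xi)\le 1+k+2|S|(M'+1)\,n(k).$$
Moreover, $d$ is finite on $W$.
\end{lemma}

\begin{proof}
Consider a chain separating $x$ from $\xi$. The second members of its root gaps form a divergent sequence, so there are at most $k$ root gaps. If $(\{t>0\},\{t\ge L\})$ is a coordinate gap of $P$ in the chain, then $t(\pi_P(x))\le0$ and $t(\xi_P)\ge L$. So $P$ is bad for $x$, and $-M'\le t(\pi_P(x))\le0$. There are at most $n(k)$ choices for $P$, and then at most $2|S|(M'+1)$ choices for $t$. This proves the inequality.

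If $\xi=y\in W$, then $\rho(x)\le\ell(x,y)$. By Lemma~\ref{l:few}, only finitely many numbers $e_P(x)$ exceed $M$, so the inequality applies for some $M'$.
\end{proof}

The next lemma corrects one bad flat, at a bounded cost elsewhere.

\begin{lemma}\label{l:move}
If $P$ is bad for $x$, then there is a $y\in W$ such that $e_P(y)\le D$, $\rho(y)\le\rho(x)+1$, and $e_Q(y)\le e_Q(x)+2D+1$ for all flats $Q$.
\end{lemma}

\begin{proof}
Let $g$ be the gate of $x$ in $R_P$. By Lemma~\ref{l:proj}(1) there is a $y\in W_Pg$ with $e_P(y)\le D$. Then $y\in R_P$ and $\Phi(g,y)\subseteq\Phi_P$.

Let $\alpha\in\xi$ be a root with $\alpha\notin\Phi_P$ and $y\notin\alpha$. Then $g\notin\alpha$. If $x\in\alpha$, then (F3), Lemma~\ref{l:proj}(2), and (O1) give $e_P(x)\le D+1$, although $P$ is bad. Hence $x\notin\alpha$. A divergent sequence has at most one term in $\Phi_P$, so $\rho(y)\le\rho(x)+1$.

Let $Q$ be orthogonal to $P$. No root of $\Phi_Q$ separates $x$ from $g$, by (F3), and none separates $g$ from $y$. So $\pi_Q(x)$ and $\pi_Q(y)$ lie in the same alcove, and $e_Q(y)\le e_Q(x)+D$.

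Let $Q$ be transverse to $P$. By Lemma~\ref{l:proj}(5), $|\pi_Q(y)-c_Q(P)|\le D$. Since $e_P(x)>2D+1$, we have $|\pi_P(x)-c_P(Q)|>D$ or $|\xi_P-c_P(Q)|>D+1$. In the first case Lemma~\ref{l:proj}(4) gives $e_Q(y)\le e_Q(x)+2D$. In the second case (O3) gives $e_Q(y)\le2D+1$.
\end{proof}

\begin{proposition}\label{p:dense}
There is an integer $C$ such that every orientation at finite distance from $W$ is at distance at most $C$ from an element of $W$.
\end{proposition}

\begin{proof}
Put $k_0=N(2K+1)$ and $n_0=n(k_0)$. Start with the element given by Lemma~\ref{l:roots}, and list its bad flats; there are at most $n_0$ of them. Go once through this list. When the current flat is bad for the current element, replace the element by the one given by Lemma~\ref{l:move}. The final element $y$ satisfies $\rho(y)\le k_0+n_0$. For every flat $Q$, listed or not, $e_Q$ was at most $M$ at some stage, so $e_Q(y)\le M+n_0(2D+1)$. Now Lemma~\ref{l:bound} bounds $d(y,\xi)$ independently of $\xi$.
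\end{proof}

\subsection{Lengthening chains}\label{s:long}
We say that a chain \emph{leads from $x\in W$ to $Z\subseteq W$} if its first half-space does not contain $x$ and its last half-space contains $Z$.

\begin{lemma}\label{l:long}
For every $k\ge1$ there is an $m(k)$ with the following property. Let $x\in W$, let $Z\subseteq W$ be nonempty, and let $\Psi$ be a set of at least $m(k)$ roots containing $Z$ but not $x$. Suppose that $\diam\pi_Q(Z)\le2D$ for every flat $Q$ with $\Phi_Q\cap\Psi\ne\emptyset$. Then a chain of length $k$ leads from $x$ to $Z$.
\end{lemma}

\begin{proof}
Choose $q\ge1$ such that, in every flat, points separated by $q$ parallel walls are at distance greater than $kL+2D+1$. Any two roots of $\Psi$ are nested or cross. By (C3) and Dilworth's theorem, for $m(k)=N(kq+1)$ the set $\Psi$ contains roots $\gamma_0\supsetneq\gamma_1\supsetneq\dots\supsetneq\gamma_{kq}$. If $\gamma_{jq}\gg\gamma_{(j+1)q}$ for all $0\le j<k$, then these pairs form the required chain.

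Otherwise, by Lemmas~\ref{l:parallel} and~\ref{l:sandwich}(1), some $q+1$ consecutive roots belong to one flat $Q$. Their walls are parallel and separate $\pi_Q(x)$ from $\pi_Q(Z)$. Since $\diam\pi_Q(Z)\le2D$, there is a coordinate function $t$ of $E_Q$ with $t(\pi_Q(x))\le0$ and $t\ge kL$ on $\pi_Q(Z)$. The gaps $(\{t>jL\},\{t\ge(j+1)L\})$, $0\le j<k$, form the required chain.
\end{proof}

Taking $Z=\{y\}$ and $\Psi=\Phi(x,y)$, we see that $\ell(x,y)\ge m(k)$ implies $d(x,y)>k$. This gives:

\begin{lemma}\label{l:proper}
The balls of $(W,d)$ are finite.
\end{lemma}

For $x\in W$ and $R\ge0$, let $\cN(x,R)$ consist of the following half-spaces:
\begin{itemize}
\item the roots $a$ with $x\notin a$ that are contained in at most $R$ roots $\gamma$ with $x\notin\gamma$;
\item the sets $\{t>0\}$, where $t$ is a coordinate function of a flat $P$ with $\ell(x,R_P)\le R$ and $-R\le t(\pi_P(x))\le0$.
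\end{itemize}
This set is finite, by (C4) and because each element of $W$ lies in $R_P$ for only finitely many flats $P$. Also $\cN(gx,R)=g\,\cN(x,R)$ for $g\in\Gamma$.

\begin{lemma}\label{l:improve}
Let $k\ge1$ and $R\ge\max\{m(k),kL\}$. If $(a,b)$ is a gap with $x\notin a$ and $a\notin\cN(x,R)$, then a chain of length $k$ leads from $x$ to $b$.
\end{lemma}

\begin{proof}
\emph{Case 1: $(a,b)$ is a root gap.} The set $\Psi$ of roots containing $a$ but not $x$ has more than $R$ elements. We check the hypothesis of Lemma~\ref{l:long} for $Z=b$. Let $\gamma\in\Psi\cap\Phi_Q$. By Lemma~\ref{l:sandwich}(2) we have $b\ll\gamma$, so $B(b,\delta_Q)\neq0$ by (F1). The root $-b$ contains $-\gamma$ and thus has unbounded projection to $E_Q$. By Lemma~\ref{l:proj}(2), it follows that $B(b,\delta_Q)>0$ and $\diam\pi_Q(b)\le D$.

\smallskip\noindent
\emph{Case 2: $a=\{t>0\}$ and $b=\{t\ge L\}$ for a coordinate function $t$ of $E_P$.} If $t(\pi_P(x))<-R$, take the gaps $(\{t>jL\},\{t\ge(j+1)L\})$ with $-k<j\le0$. Otherwise $\ell(x,R_P)>R$. Let $g$ be the gate of $x$ in $R_P$. We check the hypotheses of Lemma~\ref{l:long} for $\Psi=\Phi(x,g)$ and $Z=b$.

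All points of $\pi_P(b)$ are at distance at least $L>2D$ from $\pi_P(x)$. For $\gamma\in\Psi$ we have $x\in-\gamma$, and $B(-\gamma,\delta_P)>0$ by (F3). So Lemma~\ref{l:proj}(2) gives $b\subseteq\gamma$. Suppose moreover that $\gamma\in\Phi_Q$. Then $Q$ is transverse to $P$ by Lemma~\ref{l:orth}, and $|\pi_P(x)-c_P(Q)|\le D$ by Lemma~\ref{l:proj}(3). Hence no point of $\pi_P(b)$ is within $D$ of $c_P(Q)$. By Lemma~\ref{l:proj}(4), $\diam\pi_Q(b)\le2D$.
\end{proof}

\subsection{Proof of Proposition~\ref{p:main}}\label{s:end}
Let $\cE$ be the set of pointwise minimal elements among the admissible functions $W\to\ZZ$. Join $f,g\in\cE$ by an edge if $\|f-g\|_\infty=1$. The group $\Gamma$ acts on this graph.

\begin{lemma}\label{l:hull}
The graph $\cE$ is a Helly graph with path metric $\|f-g\|_\infty$. For $x\in W$, the function $d(x,\cdot)$ is a vertex of $\cE$, at distance $f(x)$ from $f\in\cE$.
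\end{lemma}

\begin{proof}
By minimality, every $f\in\cE$ satisfies $f(x)=\max_y(d(x,y)-f(y))$. This gives $\|f-d(x,\cdot)\|_\infty=f(x)$, and $d(x,\cdot)$ is clearly minimal. Let $f_i\in\cE$, and let $r_i\ge0$ be integers with $\|f_i-f_j\|_\infty\le r_i+r_j$. The function $\min_i(f_i+r_i)$ is admissible, so by Zorn's lemma it lies above some $f\in\cE$. Then $f\le f_i+r_i$, and the formula above yields $f\ge f_i-r_i$. Hence $\|f-f_i\|_\infty\le r_i$ for all $i$. Applied to two functions, this shows that $\|f-g\|_\infty$ is the path metric. In general it is the Helly property.
\end{proof}

Let $C$ be given by Proposition~\ref{p:dense}, and let $R$ be as in Lemma~\ref{l:improve} for $k=C+1$. For $x\in W$ and a pairwise intersecting family $F\subseteq\cN(x,R)$, let $\eta(x,F)$ consist of the half-spaces that contain a member of $F$, together with the half-spaces that contain $x$ and meet all members of $F$. Any two of these half-spaces intersect. If neither $h$ nor $h^c$ contains a member of $F$, then the one containing $x$ is of the second kind. So $\eta(x,F)$ is an orientation.

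\begin{lemma}\label{l:finite}
Every $f\in\cE$ has the form $d(\eta(x,F),\cdot)$, for some such pair $(x,F)$ with $f(x)\le C$.
\end{lemma}

\begin{proof}
If $f(x)=0$ for some $x$, take $F=\emptyset$. So assume that $f\ge1$. By Lemma~\ref{l:realize} there is an orientation $\xi$ with $d(\xi,\cdot)\le f$ on $W$. The function $d(\xi,\cdot)$ is admissible, so it equals $f$. By Proposition~\ref{p:dense}, there is an $x\in W$ with $f(x)=d(\xi,x)\le C$. Put $F=\xi\cap\cN(x,R)$ and $\eta=\eta(x,F)$. Every member of $\eta$ belongs to $\xi$ or contains $x$. By the minimality of $f$, it suffices to prove that $d(\eta,y)\le f(y)$ for all $y\in W$.

This is clear if $d(\eta,y)\le1$. So let $(a_1,b_1),\dots,(a_n,b_n)$, with $n\ge1$, be a chain separating $\eta$ from $y$. We must show that $f(y)\ge n+1$. If $a_1\notin\xi$, then the chain separates $\xi$ from $y$, and we are done. Suppose that $a_1\in\xi$. Then $a_1^c$ belongs to $\eta$ but not to $\xi$, so $x\notin a_1$. Since $F\subseteq\eta$, we have $a_1\notin F$, and hence $a_1\notin\cN(x,R)$. By Lemma~\ref{l:improve}, the first gap can be replaced by a chain of length $C+1$ leading from $x$ to $b_1$. The resulting chain has length $n+C$ and separates $x$ from $y$. Therefore
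$$f(y)\ge d(x,y)-f(x)\ge(n+C+1)-C=n+1.\qedhere$$
\end{proof}

The pairs $(x,F)$ fall into finitely many $\Gamma$-orbits, and by Lemma~\ref{l:finite} so do the vertices of $\cE$. If $f\in\cE$ satisfies $f(1)\le r$, then the corresponding $x$ satisfies $d(1,x)\le r+C$. By Lemma~\ref{l:proper} there are finitely many such pairs $(x,F)$. So the balls of $\cE$ around $d(1,\cdot)$ are finite, and $\cE$ is locally finite. The stabilizer of this vertex is trivial, so the action of $\Gamma$ is proper. Thus $\Gamma$ acts geometrically on the Helly graph $\cE$, and Proposition~\ref{p:main} is proved.

\section{Helly and virtually Helly Coxeter groups}\label{s:proofs}

We can now establish the characterization announced in the introduction.

\thmain*

The implication (i)$\Rightarrow$(ii) is (I1).

\subsection{Proof of (iii)$\Rightarrow$(i)}
Let $J$ have type $\wt A_1$, $\wt A_3=\wt D_3$, $\wt B_n$, $\wt C_n$, or $\wt D_n$. In the usual coordinates, $W_J$ acts on its Euclidean space by compositions of signed permutations and integer translations, so it preserves a grid. This grid is invariant under the stabilizer $W_J\times W_{J^\perp}$ of $\delta_J$. Distinct subsets $J$ give distinct $W$-orbits of flats. Hence the translates of these grids form a $W$-invariant grid system, and Proposition~\ref{p:main} applies with $\Gamma=W$.

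\subsection{Proof of (ii)$\Rightarrow$(iii)}\label{s:nec}
Let $J$ be irreducible affine, let $T\cong\ZZ^n$ be the translation subgroup of $W_J$, and let $W_0=W_J/T$ be its point group. We recall a standard fact, see~\cite{Hoda}. If $W_J$ acts properly and coboundedly on a geodesic space $Z$ and $z\in Z$, then $\|t\|=\lim_k d(z,t^kz)/k$ extends to a $W_0$-invariant norm on $U=T\otimes\RR$, and $d(z,tz)=\|t\|+o(\|t\|)$. So the rescaled spaces $(Z,d/k)$ converge to the normed space $U$. We call $\|\cdot\|$ the \emph{stable norm}.

Suppose that $W$ acts properly and coboundedly on an injective space $X$. We first find an injective subspace on which $W_J$ acts coboundedly. Let $I$ be a maximal subset of $J^\perp$ generating a finite group. Let $\Sigma$ be the union of $I$ and of a finite generating set of $T$ invariant under conjugation by $W_J$.

\begin{lemma}\label{l:centralizer}
The group $T$ has finite index in the centralizer $C_W(\Sigma)$.
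\end{lemma}

\begin{proof}
The proper parabolic subgroups of $W_J$ are finite, so $W_J$ is the smallest parabolic subgroup containing $T$. Therefore an element of $C_W(\Sigma)$ normalizes $W_J$. It then preserves $V_J$ and the line $\RR\delta_J$, so it lies in $W_J\times W_{J^\perp}$. The centralizer of $T$ in $W_J$ is $T$. In the Davis complex of $W_{J^\perp}$, which is CAT(0)~\cite{Davis}, the cell of $W_I$ is maximal. So its center is an isolated point of the convex fixed set of $W_I$, and hence is the only fixed point. Thus the centralizer of $I$ in $W_{J^\perp}$ fixes this point and is finite.
\end{proof}

Choose $r$ so large that the set
$$Z=\{z\in X:d(z,\sigma z)\le r\text{ for all }\sigma\in\Sigma\}$$
is nonempty. This set is $W_J$-invariant.

\begin{lemma}\label{l:Z}
The space $Z$ is injective, and $T$ acts coboundedly on it.
\end{lemma}

\begin{proof}
Let $z_i\in Z$ and $r_i$ satisfy $d(z_i,z_j)\le r_i+r_j$. The function $f=\inf_i(r_i+d(z_i,\cdot))$ on $X$ is admissible, and $\|f-f\circ\sigma^{-1}\|_\infty\le r$ for $\sigma\in\Sigma$. By (I2), the point $p(f)$ lies in $Z$ and is within $r_i$ of $z_i$ for every $i$. So $Z$ is injective.

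Fix $z_0\in Z$ and $c$ such that every point of $X$ is within $c$ of $Wz_0$. If $z\in Z$ and $d(z,gz_0)\le c$, then $g^{-1}\sigma g$ moves $z_0$ by at most $r+2c$ for each $\sigma\in\Sigma$. By properness, there are finitely many possible tuples $(g^{-1}\sigma g)_{\sigma\in\Sigma}$. So $g$ lies in one of finitely many right cosets of $C_W(\Sigma)$, and the assertion follows from Lemma~\ref{l:centralizer}.
\end{proof}

Consider the stable norm for the action of $W_J$ on $Z$. The intersection property for finite families of balls passes from $Z$ to the limit $U$, and by compactness it holds there for all families. By (I3), $U$ is isometric to $\ell_\infty^n$. So $W_0$ is an irreducible reflection subgroup of rank $n$ of the group of signed permutations of $n$ coordinates. The only such subgroups have type $B_n$ or $D_n$, where $B_1=A_1$ and $D_3=A_3$. Hence $J$ has one of the types listed in (iii). This completes the proof of Theorem~\ref{t:main}.

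\subsection{Subgroups of finite index}

\thvirtual*

\begin{proof}
For each irreducible affine $J$, let $T_J$ be the translation subgroup of $W_J$. For each nontrivial coset $uT_J$ in $W_J$, choose $t\in T_J$ with $utu^{-1}t^{-1}\ne1$. The group $W$ is finitely generated and linear, hence residually finite. Let $\Gamma$ be a normal subgroup of finite index containing none of these finitely many commutators.

If $g\in uT_J\times W_{J^\perp}$, then $gtg^{-1}t^{-1}=utu^{-1}t^{-1}$, so $g\notin\Gamma$. Thus the stabilizer of $\delta_J$ in $\Gamma$ lies in $T_J\times W_{J^\perp}$. By normality, the stabilizer in $\Gamma$ of any flat $P$ acts on $E_P$ through the translation lattice of $W_P$. It therefore preserves a grid defined by a basis of this lattice. Choose such a grid for one flat in each $\Gamma$-orbit and translate it by $\Gamma$. We obtain a $\Gamma$-invariant grid system, and $\Gamma$ is Helly by Proposition~\ref{p:main}.
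\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:median}]
Use the grid system just constructed. The half-spaces belonging to at least two of three given orientations form an orientation. This majority operation makes the set of orientations a median algebra. It is $1$-Lipschitz in each variable, since a chain separating the majorities of $(\xi,\eta,\zeta)$ and $(\xi',\eta,\zeta)$ separates $\xi$ from $\xi'$. So the orientations at finite distance from $W$ form a metric space with a Lipschitz median, which is a coarse median space. By Proposition~\ref{p:dense} it is quasi-isometric to $(W,d)$. Since $\Gamma$ acts geometrically on $\cE$, the latter is quasi-isometric to $(W,\ell)$.
\end{proof}

\section{An obstruction to weak modularity}\label{s:wm}

We finish by showing that equilateral quasi-medians restrict the stable norm so much that two affine types are excluded.

\begin{lemma}\label{l:levels}
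Let $U$ be a finite-dimensional normed space in which every triple has an equilateral quasi-median. Let $v$ be an extreme point of the unit ball, and let $\varphi$ be the differential of the norm at a unit vector $u$ where the norm is differentiable. Then $\varphi(v)\in\{-1,0,1\}$.
\end{lemma}

\begin{proof}
Let $y_1,y_2,y_3$ be an equilateral quasi-median of $0,v,ku$. Since $v$ is extreme, the points $y$ with $\|y\|+\|v-y\|=1$ form the segment $[0,v]$. So $y_1=sv$ and $y_2=tv$ with $0\le s\le t\le1$. The function $g_k(\lambda)=\|ku-\lambda v\|$ satisfies
$$g_k(0)=s+g_k(s),\qquad g_k(s)=g_k(t),\qquad g_k(1)=(1-t)+g_k(t).$$
Thus it has average slope $-1$, $0$, or $1$ on an interval of length at least $1/3$. As $k\to\infty$, the functions $g_k(\lambda)-k$ converge to $-\lambda\varphi(v)$ uniformly on $[0,1]$. The lemma follows.
\end{proof}

\thwm*

\begin{proof}
Suppose that such an action exists, and consider the stable norm on $U$ as in Subsection~\ref{s:nec}. The existence of equilateral quasi-medians passes to the limit $U$. Let $A$ be the set of extreme points of the unit ball, and let $A'$ be the set of differentials of the norm. Both sets are $W_0$-invariant. The norm is differentiable on a dense set, so it is the supremum of the elements of $A'$. In particular, $A$ spans $U$ and $A'$ spans $U^*$. By Lemma~\ref{l:levels}, $A$ generates a lattice $\Lambda$ in $U$.

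Identify $U$ and $U^*$ with the space of the root system $E_7$ or $E_8$, with roots of squared length $2$. For a root $\alpha$ and $\mu\in\Lambda$ we have $(\mu,\alpha)\alpha=\mu-s_\alpha\mu\in\Lambda$. So $(\Lambda,\alpha)$ is a nontrivial discrete subgroup of $\RR$. It does not depend on $\alpha$, because $W_0$ is transitive on roots. After rescaling the norm we may assume that it is $\ZZ$. Then $\Lambda$ contains the root lattice and is contained in the weight lattice. Hence all elements of $A$ and $A'$ are nonzero weights.

Let $v\in A$ and $\varphi\in A'$ be dominant. Then $(v,\varphi)\le1$. The products $(\omega_i,\omega_j)$ of fundamental weights are the entries of the inverse Cartan matrix; we number the weights as in~\cite{Bou}. In type $E_8$ all these entries are at least $2$, a contradiction.

In type $E_7$ all entries are at least $3/2$, except for $(\omega_1,\omega_7)=1$. So $\{v,\varphi\}=\{\omega_1,\omega_7\}$ for every such pair. It follows that $A$ and $A'$ are the orbits $W_0\omega_1$ and $W_0\omega_7$, in some order, and that their convex hulls are polar to each other. Since $(\omega_1,\omega_2)=2$, the vector $\omega_2/2$ lies in the polar of $W_0\omega_1$. But $(\omega_2/2,\omega_2)=7/4$, whereas the maximum of $(\,\cdot\,,\omega_2)$ on $W_0\omega_7$ is $(\omega_7,\omega_2)=3/2$. So $\omega_2/2$ is not in the convex hull of $W_0\omega_7$, a contradiction.
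\end{proof}

\end{document}
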